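# Gaussian fluctuations of Euclidean bipartite matching and of empirical Wasserstein distances under the null

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a central limit theorem, with a polynomial Berry–Esseen rate, for the optimal matching cost between two independent samples from the same density in dimension $d\ge5$. It holds for every power $p\ge1$ of the distance. For $1\le p\le2$ it is uniform over all pairs of densities bounded above and below on a convex body, so it covers the null hypothesis, local alternatives and fixed alternatives together. Under the null, the variance of the two-sample $W_1$ distance has exact order $n^{-1-2/d}$. We also prove the one-sample null limit theorem for every $p>1$.

## 1. Introduction

Let $P_n,Q_n$ be the empirical measures of independent i.i.d. samples $X_1,\dots,X_n\sim P$ and $Y_1,\dots,Y_n\sim Q$ in $\mathbb R^d$. Then
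$$nW_p^p(P_n,Q_n)=\min_{\pi\in S_n}\sum_i|X_i-Y_{\pi(i)}|^p$$
is the cost of the Euclidean bipartite matching.

**Known results.** Del Barrio, González-Sanz and Loubes [1] found the limit law of the empirical transport cost when $P$ has finite support. For continuous laws and $p>1$, the centered cost is asymptotically normal at scale $n^{-1/2}$ [2, 3]. But the limiting variance vanishes when $P=Q$, which is the case needed for testing. Finding the limit in this null case is Problem 3 of the survey [4].

The best results on this problem concern the one-sample cost $W_2^2(P_n,P)$ with $P$ uniform on the flat torus. Feng and Mordant [5] found a non-Gaussian limit for $d=2,3$ and a Gaussian limit for $d=4$. For $d\ge5$, Feng [6] proved a Gaussian limit and showed that the variance has order $n^{-1-4/d}$.

For bipartite matching, the leading order of the cost is known [7, 8, 9], and there are concentration results [10, 11]. The standard variance bound for $W_1$ is $O(1/n)$. For $d\ge5$ and $P=Q$, I know of no earlier limit law for the bipartite cost, for any $p$. Nor do I know of one for the one-sample cost with $p\neq2$, with a nonuniform density, or on a domain with boundary.

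**New results.** Fix $d\ge5$, a bounded convex open set $\Omega_0\subset\mathbb R^d$, and $\lambda>0$. Let $\mathcal P$ be the set of probability measures on $\Omega_0$ whose density lies between $\lambda$ and $1/\lambda$. We consider three cases.

- **(A)** $T_n=W_p^p(P_n,Q_n)$, where $1\le p\le2$ and $P,Q\in\mathcal P$ are arbitrary.
- **(B)** $T_n=W_p^p(P_n,Q_n)$, where $p>1$ and $P=Q\in\mathcal P$ has a uniformly continuous density.
- **(C)** $T_n=W_p^p(P_n,P)$, where $p>1$ and $P\in\mathcal P$ has a uniformly continuous density.

**Theorem 1.** *There is $\gamma=\gamma(d)>0$ such that, in each case and for $n\ge n_0$,*
$$\sup_{t\in\mathbb R}\left|\mathbb P\left(\frac{T_n-\mathbb ET_n}{\sqrt{\operatorname{Var}T_n}}\le t\right)-\Phi(t)\right|\le Cn^{-\gamma},$$
*where $\Phi$ is the standard normal distribution function. In case (A), $C$ and $n_0$ depend only on $\Omega_0,\lambda,p$.*

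**Theorem 2.** *For every $p\ge1$, all $P,Q\in\mathcal P$ and $n\ge n_0$,*
$$\operatorname{Var}W_p^p(P_n,Q_n)\ge \frac{(\mathbb EW_p^p(P_n,Q_n))^2}{Cn}\ge \frac{n^{-1-2p/d}}{C'}.$$
*If $P=Q\in\mathcal P$, then $\operatorname{Var}W_1(P_n,Q_n)\asymp n^{-1-2/d}$. In case (B), $\operatorname{Var}T_n=n^{-1-2p/d+o(1)}$. In case (C), $\operatorname{Var}T_n\ge n^{-1-2p/d-o(1)}$.*

In particular, the length of the shortest matching between two uniform samples in $[0,1]^d$ is asymptotically normal, with variance of order $n^{1-2/d}$.

We do not treat $d\le4$, unequal sample sizes, or the one-sample problem at $p=1$. We also do not identify a limiting variance constant.

**Method.** Freeze some of the points and average over the others. The averaged cost is semiconcave in the law of the free points, because a change of law can be realized by moving the points while keeping the matching. It is also convex in the law of each colour, by an exchange property of the assignment problem. Together these facts bound every conditional two-point interaction, essentially by an inverse Laplacian. The Green function is square integrable at infinity exactly when $d\ge5$, and this yields a martingale central limit theorem.

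Feng [6] also uses a martingale, but controls it through a random walk on the semidiscrete transport cells, which the bipartite problem does not have. Our case (A) uses no regularity theory for optimal transport.

## 2. Preliminaries

### Scaling

Put $L=n^{1/d}$ and $\Omega=L\Omega_0$. In Sections 2–6, unless stated otherwise, all points and measures are dilated by $L$. Thus $P$ and $Q$ have densities of order $1/n$ on $\Omega$. Let $F=nL^pT_n$ be the total cost, with unit mass at each point. Put $\sigma^2=\operatorname{Var}F$ and $c(z)=|z|^p$.

Throughout, $n$ is large. Constants in $\lesssim$ do not depend on $n$, and in case (A) they do not depend on $P,Q$.

List the points as $Z_1,\dots,Z_N$. In the two-sample cases $N=2n$, the order is $X_1,Y_1,X_2,\dots$, and we call $X$ and $Y$ the two colours. In case (C), $N=n$. The norm $\|\cdot\|$ is that of $L^2(P)$ or $L^2(Q)$, according to the variable. Put $\varphi_X=\mathbb E[F\mid X_1=\cdot\,]-\mathbb EF$, and define $\varphi_Y$ likewise.

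### Cells

The set $\Omega_0$ is a bi-Lipschitz image of a cube. For each *scale* $r=L2^{-k}$, $k\ge0$, the dilated images of the dyadic cubes of generation $k$ form a partition $\mathcal D_r$ of $\Omega$. Its cells have diameter $\lesssim r$ and volume $\asymp r^d$.

Each $q\in\mathcal D_r$ lies in a convex set $U_q=\Omega\cap B(z_q,Cr)$, with $z_q\in q$, which contains a ball of radius $\gtrsim r$. At each scale the sets $U_q$ have bounded overlap. Write $[a]_q$ for the root mean square of a function $a$ over $U_q$.

Let $\Pi_r$ be conditional expectation given $\mathcal D_r$, under $P$ or $Q$, and let $\Delta_r=\Pi_{r/2}-\Pi_r$. The Poincaré inequality on the sets $U_q$ gives
$$\|\theta-\Pi_r\theta\|\lesssim r\|\nabla\theta\|,\qquad \|\Delta_r\theta\|_\infty\lesssim r\max_{q\in\mathcal D_r}[\nabla\theta]_q. \tag{1}$$
The first bound also holds in every $L^t$, $1\le t\le\infty$.

### The mean

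For the two-sample cost and every $p\ge1$,
$$\mathbb EF\gtrsim n,\qquad\text{and}\qquad \mathbb EF\lesssim n\ \text{ if }P=Q. \tag{2}$$
The lower bound follows from nearest-neighbour distances.

We recall the proof of the upper bound. Take a scale $s\asymp1$ and let $u=P_n(q)/P(q)$ on each $q\in\mathcal D_s$. Then $W_p(P_n,uP)\lesssim1$. The Benamou–Brenier formula gives (see [14])
$$W_p(uP,P)\le p\sup\Big\{\int(u-1)\theta\,dP:\ \|\nabla\theta\|_{L^{p'}(P)}\le1\Big\},$$
where $p'$ is the conjugate exponent. By (1), this is $\lesssim\sum_{r>s}r\|\Delta_ru\|_{L^p(P)}$. Binomial moment bounds give $\mathbb E\|\Delta_ru\|_{L^p(P)}^p\lesssim r^{-pd/2}$, so the sum has bounded $p$-th moment.

### The longest edge

Cases (B) and (C) use the following deterministic estimate. It is stated on the undilated domain and proved in Section 7.

**Proposition 3.** *Let $p>1$, $\varepsilon\in(0,1)$, and let $P\in\mathcal P$ have a uniformly continuous density. Let $\mu=S_\#P$ and $\nu=T_\#P$, where $S,T:\Omega_0\to\overline\Omega_0$ move points by at most $h$. Suppose that $\pi_\#\mu=\nu$ and that continuous functions $f,g$ satisfy*
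$$g(y)-f(x)\le|x-y|^p\quad\text{on }\operatorname{supp}\mu\times\operatorname{supp}\nu,$$
*with equality at $(x,\pi(x))$ for $\mu$-a.e. $x$. Then every pair at which equality holds satisfies $|x-y|\le C(P,p,\varepsilon)h^{1-\varepsilon}$.*

Return to dilated units, and let $h$ be the largest $W_\infty$ distance from one of our empirical measures to $P$. By [15], for every $t$ we have $h\le C_t(\log n)^{1/d}$ outside an event of probability $O(n^{-t})$. The $W_\infty$ distance is attained by a map, because $P$ has a density.

Moving one sample point anywhere in $\Omega$ multiplies $h$ by at most $4$. Indeed, its old and new positions are joined by a chain of distinct sample points with steps at most $3h$, and we can shift mass along this chain.

Set $M=C_\varepsilon L^\varepsilon(1+h)$, with $C_\varepsilon$ large. By Proposition 3, $M$ bounds all edge lengths in case (B), for distinct points. In case (C), the closed transport cell of $X_i$ lies in $B(X_i,M)$. These bounds remain valid after moving two points. Moreover $\mathbb EM^t\lesssim_{t,\varepsilon}n^{\varepsilon t}$.

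### Weights

Let $\varrho_i$ be the distance from $Z_i$ to the nearest other sample point. In the two-sample problem the optimal matching is almost surely unique; let $D_i$ be the length of its edge at $Z_i$. Define
$$a_i=1+\varrho_i^{-1},\quad b_i=(1+D_i)^{p-1}\qquad\text{in case (A)},$$
$$a_i=M^{2d+p}(1+\varrho_i^{-1}),\quad b_i=M^{p-1}\qquad\text{in cases (B), (C)}.$$
Regard these as functions of $Z_i$, with the other points frozen, and set
$$\Theta_i=\sup_r\max_{q\in\mathcal D_r}\frac{r^2[a_i]_q+r[b_i]_q}{rL}.$$

**Lemma 4.** *We have $\mathbb E(a_i^2+b_i^2)\lesssim A^2$ and $\mathbb E\Theta_i^t\lesssim_tA^t$ for all $t\ge1$. Here $A^2=1+\mathbb EF/n$ in case (A). In cases (B) and (C), $A$ can be taken to be an arbitrarily small positive power of $n$.*

*Proof.* Since $\mathbb P(\varrho_i\le t)\lesssim t^d$, we have $\mathbb E\varrho_i^{-4}\lesssim1$. In case (A), $2p-2\le p$, so $\mathbb Eb_i^2\lesssim1+\mathbb EF/n$.

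For any positions of the other points, splitting at $\varrho_i=r/L$ gives
$$\int_{U_q}\varrho_i^{-2}\,dZ_i\lesssim r^d(L/r)^2+n(r/L)^{d-2}\lesssim r^{d-2}L^2.$$
Thus $[\varrho_i^{-1}]_q\lesssim L/r$. In case (A) we also have $b_i\lesssim L$, so $\Theta_i\lesssim1$. In the other cases $\Theta_i\lesssim M^{2d+p}$, and both claims follow from the moments of $M$. ∎

From now on, $\Theta$ denotes any nonnegative random variable with $\mathbb E\Theta^t\lesssim_tA^t$ for all $t\ge1$.

## 3. Two deterministic inequalities

Fix $n-2$ rows of an $n\times n$ cost matrix. Let $f(a,b)$ be the optimal assignment cost when the remaining two rows are $a,b\in\mathbb R^n$.

**Lemma 5.** *For each row $z$, the kernel*
$$\Gamma(a,b)=f(a,b)-f(a,z)-f(b,z)+f(z,z)$$
*is nonnegative and positive semidefinite.*

This tree structure is known in discrete convex analysis [12]. A related concavity property of randomized rounding appears in [13]. We include the proof.

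*Proof.* Superimpose optimal assignments for $(a,b)$ and $(e,z)$, treating these four rows as distinct vertices. All other vertices have degree two. By parity, the alternating path starting at $a$ ends at $e$ or at $z$. Exchanging the two assignments along this path gives
$$f(a,b)+f(e,z)\ge\min\{f(e,b)+f(a,z),\ f(z,b)+f(a,e)\}.$$
Equivalently, $\Gamma(a,b)\ge\min\{\Gamma(a,e),\Gamma(e,b)\}$. Taking $e=z$ shows that $\Gamma\ge0$.

For each $t\ge0$, the relation $\Gamma>t$ is symmetric and transitive. On any finite set its indicator is therefore a sum of all-ones diagonal blocks. Hence $\Gamma=\int_0^\infty\mathbf 1_{\{\Gamma>t\}}\,dt$ is positive semidefinite. ∎

We also write $f(x,z)$ for $F$ as a function of $X_1=x$ and $X_2=z$. In the two-sample problem, Lemma 5 and continuity give
$$\iint f(x,z)\,g(dx)\,g(dz)\ge0 \tag{3}$$
for every finite signed measure $g$ on $\Omega$ of total mass zero. The same holds for two $Y$ variables.

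**Lemma 6.** *At almost every configuration $Z$, we have $|\nabla_iF|\lesssim b_i$. For $\max_i|\xi_i|\le1/2$, put*
$$\mathcal R(\xi)=F(Z+\xi)-F(Z)-\sum_i\nabla_iF\cdot\xi_i.$$

1. *In cases (A) and (B), $\mathcal R(\xi)\le C\sum_i a_i|\xi_i|^2$.*
2. *In case (C), $|\mathcal R(\xi)|\le C\sum_i a_i|\xi_i|^2$ when $\xi$ is small enough, depending on $Z$. The same bound holds for all admissible $\xi$ with a constant depending on $n$.*

*Proof.* For $z\ne0$ and $|w|\le1$,
$$0\le c(z+w)-c(z)-\nabla c(z)\cdot w\lesssim\big(|z|^{-1}+(1+|z|)^{(p-2)_+}\big)|w|^2. \tag{4}$$
This is Taylor's formula if $|w|\le|z|/2$. Otherwise the middle expression is $\lesssim|w|\lesssim|w|^2/|z|$. Keeping the optimal matching as a competitor now gives part 1 and identifies the gradient.

In case (C), semidiscrete duality reads
$$F=\max_{\omega\in\mathbb R^n}\Big\{\sum_i\omega_i+n\int\min_i\big(c(X_i-y)-\omega_i\big)\,dP(y)\Big\}.$$
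Take a maximizer, with closed cells $V_i\subset\overline\Omega$. Each cell has $P$-mass $1/n$. Put
$$\delta_i(y)=c(X_i+\xi_i-y)-c(X_i-y),\qquad \gamma_{ij}(y)=c(X_j-y)-\omega_j-c(X_i-y)+\omega_i.$$
Keeping the cells gives an upper bound on $F(Z+\xi)$, and keeping $\omega$ gives a lower bound. Together,
$$0\le F(Z)+n\sum_i\int_{V_i}\delta_i\,dP-F(Z+\xi)\lesssim\sum_{i\ne j}\int_{V_i}\big(|\delta_i|+|\delta_j|-|\gamma_{ij}|\big)_+\,dy. \tag{5}$$
By (4), $n\int_{V_i}\delta_i\,dP$ is linear in $\xi_i$, with coefficient $O(M^{p-1})$, up to an error $O(M^p|\xi_i|^2)$.

To bound a term on the right of (5), write $\ell=|X_i-X_j|$, $t=|\xi_i|+|\xi_j|$ and $R(y)=|y-X_i|+|y-X_j|$. Then $|\delta_i|+|\delta_j|\lesssim t(R+t)^{p-1}$. Since $p>1$,
$$(\nabla c(z)-\nabla c(z'))\cdot(z-z')\gtrsim|z-z'|^2(|z|+|z'|)^{p-2}. \tag{6}$$
So $\gamma_{ij}$ is monotone along lines parallel to $X_i-X_j$, with slope $\gtrsim\ell R^{p-2}$.

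On a shell $R\asymp r\ge t$, the integrand is therefore supported on a set of volume $\lesssim tr^d/\ell$. The shell contributes $\lesssim t^2r^{d+p-1}/\ell$. The region $R\le t$ is empty unless $\ell\le t$, and then contributes $\lesssim t^{d+p}\le t^2/\ell$. Summing over shells proves the bound with an $n$-dependent constant.

If $\ell>2M$, then $\gamma_{ij}>0$ on the compact set $V_i$, so the term vanishes for small $\xi$. If $\ell\le2M$, then $R\le4M$ on $V_i$, so the term is $\lesssim M^{d+p-1}t^2/\ell$. Each $i$ has $O(M^d)$ such neighbours $j$, because their cells have volume $\asymp1$ and lie in $B(X_i,3M)$. This proves part 2. ∎

## 4. The interaction estimate

Let $I$ be a set of $m\ge2$ indices, which we call *free*. In the two-sample cases, assume that $I$ contains at least $m/4$ indices of each colour. Let $\mathbb E_I$ integrate the free points while the others stay frozen.

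For distinct $i,j\in I$, put
$$k(z,z')=\mathbb E_I[F\mid Z_i=z,\ Z_j=z'].$$
Let $K=K^I_{ij}$ be $k$ centered in each variable, viewed as an integral operator between the corresponding $L^2$ spaces. Put $\eta(r)=r^{-d/2}(r^2+r)$.

**Proposition 7.** *For all scales $R,s$,*
$$\|\Pi_sK\Pi_s\|_{\rm op}\lesssim\frac{\Theta L^2}{m},\qquad \mathbb E\|\Pi_RK\Pi_s\|_{\rm HS}^2\lesssim\frac{A^2n}{m^2}\,\eta(R)\eta(s). \tag{7}$$

*Proof.* Let $\bar a(z)$ be the sum of $\mathbb E_I[a_l\mid Z_l=z]$ over one free index $l$ of each colour, and define $\bar b$ likewise. For a vector field $v$, set
$$\mathcal E(v)=\int_\Omega\big(\bar a|v|^2+\bar b|v||\nabla v|\big)\,dz.$$
Write $k(g,g')=\iint k(z,z')g(z)g'(z')\,dz\,dz'$.

**Step 1.** We show that, for $v,w\in C_c^\infty(\Omega;\mathbb R^d)$,
$$|k(\operatorname{div}v,\operatorname{div}w)|\lesssim\frac nm\,\mathcal E(v)^{1/2}\mathcal E(w)^{1/2}. \tag{8}$$

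Consider first the two-sample cases, with $m_1$ free $X$'s and $m_2$ free $Y$'s. Put $g=-\operatorname{div}v$ and $g'=-\operatorname{div}w$. For small $|t|$, let $\Psi(t)$ be the mean cost when the free points have laws $P+tg\,dz$ and $Q+tg'\,dz$. This is a polynomial in $t$, and
$$\Psi''(0)=m_1(m_1-1)k_{XX}(g,g)+2m_1m_2k_{XY}(g,g')+m_2(m_2-1)k_{YY}(g',g'), \tag{9}$$
where the subscripts give the colours of the two variables.

We realize this change of law by moving points. The density $\rho$ of $P$ is at least $\rho_0=\lambda/n$. Mark a free $X$-point at $z$ with probability $\rho_0/\rho(z)$, and move the marked points along the flow of $v/(\rho_0+tg)$. By the continuity equation, their density at time $t$ is $\rho_0+tg$. A marked point has displacement
$$\xi(t)=\frac{t}{\rho_0}v+\frac{t^2}{2\rho_0^2}\big((v\cdot\nabla)v-gv\big)+O(t^3).$$
Treat the $Y$'s in the same way, using $w$.

Apply Lemma 6 at times $t$ and $-t$, and add. The terms linear in $t$ cancel. Taking expectations, dividing by $t^2$ and letting $t\to0$ gives
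$$\Psi''(0)\le Cmn\,\big(\mathcal E(v)+\mathcal E(w)\big). \tag{10}$$

By (3), the two diagonal terms in (9) are nonnegative. If $m_1\ge2$, taking $w=0$ gives $0\le k_{XX}(g,g)\lesssim(n/m)\mathcal E(v)$. The Cauchy–Schwarz inequality for this positive form proves (8) for two $X$'s, and the same argument applies to two $Y$'s. For opposite colours, drop the diagonal terms, replace $(v,w)$ by $(\pm\tau v,w/\tau)$, and optimize in $\tau$.

In case (C), split the free points into two groups of comparable sizes, and move one group with $v$ and the other with $w$. Formula (9) holds with all three kernels equal to $k$. Lemma 6(2) and the reverse Fatou lemma give (10) for $|\Psi''(0)|$. Subtracting the identities (9) for $w$ and $-w$, then optimizing as before, proves (8).

Since $\bar a,\bar b\in L^2(\Omega)$ almost surely, (8) extends to $v,w\in W_0^{1,4}(\Omega)$.

**Step 2.** Let $u$ be in the range of $\Delta_r$, and let $\rho$ be the density of the relevant colour. For $q\in\mathcal D_r$, the function $g_q=u\rho\mathbf 1_q$ has integral zero, and
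$$\|g_q\|_\infty^2\lesssim n^{-1}r^{-d}\|u\mathbf 1_q\|^2.$$
Bogovskii's theorem [16, §III.3] provides $v_q\in W^{1,4}_0(U_q)$ with
$$\operatorname{div}v_q=g_q,\qquad r^{-1}\|v_q\|_{L^4}+\|\nabla v_q\|_{L^4}\lesssim\|g_q\|_{L^4}.$$
The constant is uniform because $U_q$ is convex, with diameter comparable to its inradius.

Put $\beta_q=r^2[\bar a]_q+r[\bar b]_q$. Using $|v||\nabla v|\le r^{-1}|v|^2+r|\nabla v|^2$, bounded overlap and Cauchy–Schwarz, we obtain
$$\mathcal E\Big(\sum_qv_q\Big)\lesssim\frac1n\sum_q\beta_q\|u\mathbf 1_q\|^2.$$
Let $B_r$ be the operator on the range of $\Delta_r$ that multiplies by $\beta_q$ on $q$. By (8),
$$\Delta_rK\Delta_{r'}=m^{-1}B_r^{1/2}\,H\,B_{r'}^{1/2}\quad\text{for some }H\text{ with }\|H\|_{\rm op}\lesssim1.$$
Lemma 4 and Jensen's inequality give
$$\|B_r\|_{\rm op}\le\Theta rL,\qquad \mathbb E\|B_r\|_{\rm HS}^2\lesssim\sum_q\mathbb E\beta_q^2\lesssim A^2n\,\eta(r)^2,$$
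with the same $\Theta$ for all $r$.

The block $(r,r')$ therefore has operator norm $\lesssim\Theta L\sqrt{rr'}/m$. Summing over scales proves the first bound in (7). Next,
$$\|B_r^{1/2}HB_{r'}^{1/2}\|_{\rm HS}^2=\operatorname{Tr}(B_rHB_{r'}H^*)\lesssim\|B_r\|_{\rm HS}\|B_{r'}\|_{\rm HS}.$$
The blocks are orthogonal in the Hilbert–Schmidt inner product, and $\sum_{r>R}\eta(r)\lesssim\eta(R)$ because $d\ge5$. This proves the second bound. ∎

## 5. Lower bounds on the variance

Write $\mathbb E[F\mid X_1,X_2]=\mathbb EF+\varphi_X(X_1)+\varphi_X(X_2)+K(X_1,X_2)$. Orthogonality in the Hoeffding decomposition gives
$$n\|\varphi_X\|^2+\tbinom n2\|K\|_{\rm HS}^2\le\sigma^2.$$
Let $\epsilon\le1$, and let $(w,w')\in\Omega^2$ be independent of the sample. Suppose that its marginal densities are $\lesssim1/n$ and its joint density is $\lesssim\epsilon^{-d}/n$. Then Cauchy–Schwarz gives
$$|\mathbb Ef(w,w')-\mathbb EF|\lesssim\epsilon^{-d/2}\sigma/\sqrt n. \tag{11}$$

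Below, $x,z$ are uniform on $\{y\in\Omega:\operatorname{dist}(y,\partial\Omega)>4\}$, and $U$ is uniform on the unit ball. They are independent of each other and of the sample.

### Two samples

We prove $\sigma^2\gtrsim(\mathbb EF)^2/n$ for all $p\ge1$ and $P,Q\in\mathcal P$.

**Step 1: reduction to $\mathbb EF\lesssim n$.** By (3), the mean cost is convex in $t\in[0,1]$ when the $X$'s have law $P+t(Q-P)$. Its derivative at $0$ is $n\int\varphi_X\,d(Q-P)$, and its value at $1$ is at most $C_1n$ by (2). Hence
$$\mathbb EF-C_1n\lesssim n\|\varphi_X\|\le\sqrt n\,\sigma.$$
This suffices when $\mathbb EF\ge2C_1n$. Assume from now on that $\mathbb EF\le2C_1n$, so that $\mathbb ED_1^p\lesssim1$. We must show that $\sigma^2\gtrsim n$.

**Step 2: a gap inequality.** Write $c_j(x)=c(x-Y_j)$. Then $f(x,z)=\min_j(c_j(x)+\omega_j)$, where the numbers $\omega_j$ do not depend on $x$. Let $J(x)$ be the minimizing index. Let $\mathrm{gap}$ be the second smallest of these $n$ values minus the smallest.

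Let $a$ be the cost row of $x$ with entry $J(x)$ raised by $\mathrm{gap}$. Then $f(a,z)=f(x,z)+\mathrm{gap}$. Also $f(a,x)=f(x,x)$, because one of two copies of $x$ must avoid column $J(x)$. The inequality $\Gamma(a,x)\ge0$ of Lemma 5 becomes
$$f(x,x)+f(z,z)-2f(x,z)\ge\mathrm{gap}. \tag{12}$$

**Step 3: $\mathbb E\,\mathrm{gap}\gtrsim1$.** For $t\in(0,1)$, let $\tau$ range over $\pm te_1,\dots,\pm te_d$. The laws of $(x,z)$ and $(x+\tau,z)$ have bounded densities with respect to $P\otimes P$. So there is $R\ge1$, independent of $n$ and $t$, such that with probability at least $0.9$ all the points $Y_{J(x)},Y_{J(x+\tau)}$ lie in $B(x,R)$.

Suppose that on this event $J(x)=j\ne k=J(x+\tau)$. Then $|c_j(x)-c_k(x)+\omega_j-\omega_k|\le C_Rt$. Integrating first in $x$ and summing over $j,k$, the probability that this happens is at most
$$C\int_{|y|\le2R}\ \sup_{u\in\mathbb R}\operatorname{Leb}\big\{w\in B(0,R):|c(w)-c(w-y)-u|\le C_Rt\big\}\,dy.$$
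For $y\ne0$, all level sets of $w\mapsto c(w)-c(w-y)$ are null. The bound therefore tends to zero with $t$, uniformly in $n$.

Fix $R'\ge2R$, requiring also $(R')^{p-1}\ge2R^{p-1}$ if $p>1$. By a union bound there is $\alpha>0$ such that, with probability at least $0.9$:

- $|x-Y_k|\ge\alpha$ for all $k$;
- $|\nabla c_j(x)-\nabla c_k(x)|\ge\alpha$ for all distinct $Y_j,Y_k\in B(x,R')$.

On this event, take $Y_j\in B(x,R)$ and any $k\ne j$, and put $\chi=c_k-c_j$. We claim that
$$\min_\tau\chi(x+\tau)\le\chi(x)-t^3 \tag{13}$$
once $t$ is small in terms of $R,R',\alpha$. There are three cases.

- If $Y_k\in B(x,R')$, then $|\nabla\chi(x)|\ge\alpha$, and the second derivatives of $\chi$ are bounded near $x$.
- If $Y_k\notin B(x,R')$ and $p>1$, then $|\nabla\chi(x)|\gtrsim|x-Y_k|^{p-1}$. Near $x$, the second derivatives are at most a constant times this quantity.
- If $Y_k\notin B(x,R')$ and $p=1$, the Laplacian of $\chi$ at $x$ is at most $-(d-1)/(2R)$, and the third derivatives are bounded near $x$.

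Taylor's formula gives (13) in each case; in the last one, average over $\tau$.

Fix a small $t$. With probability at least $1/2$, (13) holds for $j=J(x)$ and all $k\neq j$, and $J(x+\tau)=j$ for all $\tau$. Taking $k$ to be the second-best index gives $\mathrm{gap}\ge t^3$. By (12),
$$\mathbb Ef(x,x)-\mathbb Ef(x,z)\gtrsim1. \tag{14}$$

**Step 4: leaving the diagonal.** Let $D(w)$ be the length of an optimal edge at $w$ when $(X_1,X_2)=(w,x)$. Suppose that $D(w)\ge2$, and let $e$ be the unit vector from $w$ towards its partner. For $w'\in B(w+e,1/2)$, using each optimal matching as a competitor for the other gives
$$D(w)^{p-1}\lesssim f(w,x)-f(w',x)\lesssim(1+D(w'))^{p-1}.$$
So the Lipschitz constant of $f(\cdot,x)$ on $B(x,1)$ is $\lesssim\int_{B(x,3)}(1+D(w))^{p-1}dw$. By exchangeability and Hölder's inequality, the mean of this integral is
$$\lesssim\mathbb E\big[(1+D_1)^{p-1}\,\#\{i\ne1:|X_i-X_1|\le3\}\big]\lesssim1.$$
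Thus (14) remains true with $f(x+\epsilon U,x)$ in place of $f(x,x)$, for a small fixed $\epsilon$. Applying (11) to both terms gives $\sigma^2\gtrsim n$. ∎

### One sample

We prove $\sigma^2\ge n^{1-o(1)}$ in case (C). Let $M_0=n^{2\varepsilon}$. The event $M>M_0$ has probability smaller than any power of $n$, and $F\lesssim nL^p$. We may therefore ignore this event in the expectations below. Off it, $f$ is $O(M_0^{p-1})$-Lipschitz.

When $X_1=X_2=x$, the region $V$ sent to $x$ has volume $\asymp1$ and lies in $B(x,M_0)$. Let $\zeta(y)=\partial_1c(x-y)$, and let $\zeta_0$ be its $P$-median on $V$. Send the lower half of $V$ to $x+te_1$ and the upper half to $x-te_1$. By (4), for $0<t\le1$,
$$f(x+te_1,x-te_1)\le f(x,x)-tn\int_V|\zeta-\zeta_0|\,dP+CM_0^pt^2.$$

Applying (6) on lines parallel to $e_1$ shows that, for $\alpha$ small compared with $1/M_0$,
$$\operatorname{Leb}\{y\in B(x,M_0):|\zeta(y)-\zeta_0|\le\alpha\}\lesssim M_0^{d-1}(M_0\alpha)^{1/p}.$$
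Hence $n\int_V|\zeta-\zeta_0|\,dP\gtrsim M_0^{-C}$. Here and below, the exponents depend only on $d,p$. Taking $t$ to be a suitable negative power of $M_0$ gives
$$\mathbb Ef(x,x)-\mathbb Ef(x+te_1,x-te_1)\gtrsim M_0^{-C}.$$
This inequality survives adding $\epsilon U$ to the first argument of both terms, where $\epsilon$ is another negative power of $M_0$. Now (11) gives $\sigma^2\gtrsim nM_0^{-C}$. Since $\varepsilon$ is arbitrary, the claim follows. ∎

## 6. Variance upper bounds and the central limit theorem

### The martingale

Fix a scale $s\le1$, and let $G$ be obtained from $F$ by applying $\Pi_s$ in every variable. These orthogonal projections commute, so (1) and Lemmas 4 and 6 give
$$\sigma^2-\operatorname{Var}G=\mathbb E(F-G)^2\lesssim A^2s^2n. \tag{15}$$
By Jensen's inequality, (7) also holds for the kernels of $G$. In the martingale estimates below, $K^I_{ij}$ denotes these kernels.

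Define the random functions
$$\psi_k(z)=\mathbb E[G\mid Z_1,\dots,Z_{k-1},Z_k=z]-\mathbb E[G\mid Z_1,\dots,Z_{k-1}].$$
Then $G-\mathbb EG=\sum_k\psi_k(Z_k)$ is a sum of martingale differences. Its total conditional variance is $V=\sum_k\|\psi_k\|^2$. From (1), for every scale $R\ge s$,
$$\mathbb E\|(1-\Pi_R)\psi_k\|^2\lesssim A^2R^2,\qquad\|\psi_k\|_\infty\lesssim\sum_r\Theta rL\lesssim\Theta L^2. \tag{16}$$

Put $m_k=N-k+1$. Revealing the points before $Z_k$ one at a time gives
$$\psi_k-\mathbb E\psi_k=\sum_{i<k}K^{\{i,\dots,N\}}_{ki}(\cdot,Z_i).$$
The summands are orthogonal martingale differences in $L^2$. For $R\ge1$, (7) therefore yields
$$\mathbb E\|\Pi_R(\psi_k-\mathbb E\psi_k)\|^2\lesssim A^2\,\frac n{m_k}\,R^{2-d/2}s^{-d/2}.$$
Choose $R\asymp(n/m_k)^{2/d}$. If this exceeds $L$, take $R=L$ instead, in which case the left side vanishes. Combining with (16),
$$\mathbb E\|\psi_k-\mathbb E\psi_k\|^2\lesssim A^2s^{-d/2}(n/m_k)^{4/d}. \tag{17}$$

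### Proof of Theorem 2

The lower bounds were proved in Section 5. It remains to prove the two-sample upper bounds when $P=Q$. By symmetry, $\varphi_X=\varphi_Y=:\varphi$.

Take $s\asymp1$. We have $\mathbb E\psi_k=\Pi_s\varphi$. Since $4/d<1$, summing (17) and using (15) gives
$$\sigma^2\le2n\|\varphi\|^2+CA^2n. \tag{18}$$
Write
$$\mathbb E[F\mid X_1=x,Y_1=y]=\mathbb EF+\varphi(x)+\varphi(y)+K(x,y). \tag{19}$$
Hoeffding orthogonality and (18) give $n^2\|K\|_{\rm HS}^2\lesssim A^2n$.

Let $F_0$ be the matching cost without $X_1,Y_1$, and suppose that $x,y$ lie in the same cell $q\in\mathcal D_s$. For $p=1$, the triangle inequality gives $|F-F_0|\le|x-y|\lesssim1$. In case (B), $|F-F_0|\lesssim M^p$: for one direction match $x$ with $y$, and for the other match their two partners with each other. So (19) equals $\mathbb EF_0+O(A')$, where $A'=1$ if $p=1$ and $A'=\mathbb EM^p$ otherwise.

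Let $K_q$ be the $P\otimes P$-average of $K$ over $q\times q$. Averaging (19) shows that
$$2\Pi_s\varphi=\mathbb EF_0-\mathbb EF-K_q+O(A')\quad\text{on }q.$$
Moreover $\sum_qP(q)K_q^2\lesssim n\|K\|_{\rm HS}^2\lesssim A^2$. Since $\Pi_s\varphi$ has mean zero, $\|\Pi_s\varphi\|\lesssim A+A'$. By (1), the same bound holds for $\|\varphi\|$.

Now (18) gives $\sigma^2\lesssim n$ for $p=1$, and $\sigma^2\le n^{1+o(1)}$ in case (B). Dividing by $n^2L^{2p}$ completes the proof. ∎

### Proof of Theorem 1

Multiply $F$ and $A$ by $\sqrt n/\sigma$. The estimates (7) and (15)–(17) are homogeneous, so they remain valid. Now $\sigma^2=n$. By Section 5, $A$ is bounded in case (A), and is at most an arbitrarily small power of $n$ in cases (B) and (C).

Write $x\preceq y$ if $x\le C_\varepsilon n^\varepsilon y$ for every $\varepsilon>0$. Each variable $\Theta$ exceeds $n^\varepsilon A$ with probability smaller than any power of $n$. All quantities below have polynomially bounded moments, so these exceptional events are negligible by Cauchy–Schwarz. We may thus use $\Theta\preceq1$.

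Put
$$\kappa=L^2/\sqrt n\le n^{-1/10},\qquad\delta=n^{-1/25},$$
and choose the scale $s$ with $s^d\asymp n^{-1/250}$. By (15), $\mathbb EV=\operatorname{Var}G\sim n$.

We show that $V$ concentrates. Since $\|\mathbb E\psi_k\|^2\le\sigma^2/n=1$, (17) bounds the contribution of the last increments:
$$\sum_{k:\,m_k\le\delta n}\mathbb E\|\psi_k\|^2\preceq ns^{-d/2}\delta^{1-4/d}. \tag{20}$$

Now let $m_k>\delta n$ and $i<k$, and let $\mathbb E_i$ integrate $Z_i$ alone. With $K=K_{ki}^{\{i\}\cup\{k,\dots,N\}}$, we have
$$\psi_k=\mathbb E_i\psi_k+K(\cdot,Z_i).$$
Neither $K$ nor $\mathbb E_i\psi_k$ depends on $Z_i$. Expanding the square,
$$\mathbb E_i\big(\|\psi_k\|^2-\|\mathbb E_i\psi_k\|^2\big)^2\lesssim\|K\|_{\rm op}^2\|\mathbb E_i\psi_k\|^2+\|K\|_{\rm HS}^2\sup_z\|K(\cdot,z)\|^2.$$
The kernel is constant in $z$ on cells of probability $\asymp s^d/n$, so
$$\sup_z\|K(\cdot,z)\|^2\lesssim ns^{-d}\|K\|_{\rm op}^2.$$
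By (7), $\|K\|_{\rm op}\preceq L^2/(\delta n)$ and $\mathbb E\|K\|_{\rm HS}^2\preceq s^{-d}/(\delta^2n)$. Summing over $i$, the Efron–Stein inequality gives
$$\operatorname{Var}\|\psi_k\|^2\preceq\kappa^2\delta^{-2}\big(\mathbb E\|\psi_k\|^2+s^{-2d}\delta^{-2}\big).$$
Sum these standard deviations, use $\sum_k\mathbb E\|\psi_k\|^2\le n$, and add (20). The result is
$$\mathbb E\Big|\frac V{\mathbb EV}-1\Big|\preceq s^{-d}\big(\delta^{1-4/d}+\kappa\delta^{-2}\big)\lesssim n^{-1/250}. \tag{21}$$

We now use the Heyde–Brown theorem [17]. It states that for martingale differences $\xi_k$ with $\sum_k\mathbb E\xi_k^2=1$, and $0<\theta\le1$, the Kolmogorov distance from $\sum_k\xi_k$ to $N(0,1)$ is at most
$$C_\theta\Big(\sum_k\mathbb E|\xi_k|^{2+2\theta}+\mathbb E\Big|\sum_k\mathbb E[\xi_k^2\mid\mathcal F_{k-1}]-1\Big|^{1+\theta}\Big)^{1/(3+2\theta)}.$$
Apply it with $\xi_k=\psi_k(Z_k)/\sqrt{\mathbb EV}$ and $\theta=1/500$. By (16), $|\xi_k|\preceq\kappa$ and $V/\mathbb EV\preceq L^4\le n$. So the first term is $\preceq\kappa^{2\theta}$, and by (21) the second is $\preceq n^{\theta-1/250}$. This proves a polynomial rate for $G$.

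By (15), the standardized versions of $F$ and $G$ are at $L^2$ distance $\preceq s$. By Chebyshev's inequality, passing from $G$ to $F$ adds $\preceq s^{2/3}$ to the Kolmogorov distance. All exponents depend only on $d$. ∎

## 7. Proof of Proposition 3

We follow the harmonic approximation scheme of [19], developed for $p$-costs in [20]. For uniform points on the torus, [11] proves displacement bounds with only logarithmic losses. We need a boundary and a variable density, and we use a compactness argument.

Call $(x,y)$ a *contact pair* if $g(y)-f(x)=|x-y|^p$. We may assume that $h$ is small. For $z\in\overline\Omega_0$, set
$$E(z,r)=r^{-d}\int|\pi(x)-x|^p\,\mathbf 1\{x\in B(z,r)\text{ or }\pi(x)\in B(z,r)\}\,d\mu(x).$$

**Step 1: one long edge forces many.** Let $(x,y)$ be a contact pair, with $D=|x-y|$ and $e=(y-x)/D$. Any other contact pair $(x',y')$ satisfies
$$c(x-y)-c(x'-y)\le c(x-y')-c(x'-y').$$
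If $t\le D$ and $x'\in B(x+te,t/2)$, this gives
$$\tfrac t2D^{p-1}\le2tp\,(|x'-y'|+2t)^{p-1}.$$
Hence $|x'-y'|\gtrsim D$ when $t$ is at most a small multiple of $D$. By convexity of $\Omega_0$, the ball $B(x+te,t/2)$ has $\mu$-mass $\gtrsim t^d$ if $t\ge4h$.

The same argument works near $y$. So if $r\ge16h$ and a contact pair has an endpoint in $B(z,r/2)$, then
$$D\lesssim h\qquad\text{or}\qquad\min(D,r)^dD^p\lesssim r^dE(z,r). \tag{22}$$

**Step 2: passing to a smaller scale.** We claim that there is $C_0$ with the following property. For every $\theta\in(0,1/100)$ there is $\delta\in(0,1)$ such that
$$r\le\delta,\quad h/\delta\le E(z,r)^{1/p}\le\delta r\quad\Longrightarrow\quad E(z,\theta r)\le C_0E(z,r). \tag{23}$$

Fix $\theta$, and take a sequence of configurations satisfying the hypotheses with $\delta\to0$. It suffices to bound the ratio of the two energies along a subsequence, by a constant depending only on $\Omega_0,\lambda,p$.

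Rescale so that $z=0$ and $r=1$, multiplying the measures by $r^{-d}$. Put $\ell=E(0,1)^{1/p}$. In the new units, $\ell\to0$ and $h/\ell\to0$. By (22), edges with an endpoint in $B_{1/2}$ have length $o(1)$.

Let $O_k$ be the intersection of the rescaled domain with $B_{1/2}$. These convex sets contain balls of a fixed radius. Along a subsequence they converge to an open convex set $O$ with $0\in\overline O$. By uniform continuity, we may also assume that the rescaled densities converge uniformly on bounded sets to a constant $\rho_0>0$.

On $O_k$, define
$$u_k=\ell^{1-p}f\circ S,\qquad j_k=\ell^{-1}(\pi\circ S-S).$$
The fields $j_k$ are bounded in $L^p$. Since $f(x)-f(x')\le c(x'-\pi(x))-c(x-\pi(x))$, we have
$$|u_k(w)-u_k(w')|\lesssim\ell\,(1+|j_k(w)|+|j_k(w')|)^{p-1}\qquad\text{when }|w-w'|\lesssim\ell. \tag{24}$$

Mollify $u_k$ at scale $\ell$, normalizing the kernel to have mass one in $O_k$. By (24), the mollified function is within $O(\ell)$ of $u_k$ in $L^{p'}$, and its gradient is bounded in $L^{p'}$. The sets $O_k$ have uniform Poincaré and extension constants. After adding a common constant to $f$ and $g$ and passing to a subsequence, we obtain
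$$u_k\mathbf 1_{O_k}\to u\mathbf 1_O\ \text{ in }L^{p'},\qquad j_k\mathbf 1_{O_k}\rightharpoonup j\mathbf 1_O\ \text{ in }L^p,$$
with $u\in W^{1,p'}(O)$ and $\|j\|_{L^p}\lesssim1$.

For $\chi\in C_c^\infty(B_{1/2})$,
$$\int(\chi\circ\pi-\chi)\,d\mu=\int\chi\,d(\nu-\mu)=O(h).$$
Dividing by $\ell$ and passing to the limit gives
$$\int_Oj\cdot\nabla\chi=0. \tag{25}$$
By density, this extends to test functions in $W^{1,p'}(O)$ that vanish near $\partial B_{1/2}$.

Now let $\chi\ge0$. Since $(x,\pi(x))$ is a contact pair,
$$\int(\chi\circ\pi)\,|\pi-\mathrm{id}|^p\,d\mu=\Big[\int\chi g\,d\nu-\int\chi f\,d\mu\Big]-\int f\,(\chi\circ\pi-\chi)\,d\mu.$$
Divide by $\rho_0\ell^p$. The left side becomes $\int\chi|j_k|^p+o(1)$. The last term, with its sign, tends to $-\int_O u\,j\cdot\nabla\chi$, which equals $\int_O\chi\,j\cdot\nabla u$ by (25).

To bound the bracket, take $\zeta\in C_c^\infty(O;\mathbb R^d)$ and use
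$$g(T(w))\le f\big(S(w-\ell\zeta(w))\big)+(\ell|\zeta(w)|+2h)^p.$$
After normalization, replacing $\chi\circ T$ and $\chi\circ S$ by $\chi$ costs $O(h/\ell)$. By (24), replacing the density by $\rho_0$ then costs $o(1)$. The normalized bracket is therefore at most
$$\int\chi|\zeta|^p+\int\chi(w)\,\frac{u_k(w-\ell\zeta(w))-u_k(w)}{\ell}\,dw+o(1).$$
By a change of variables, the second integral tends to $\int u\operatorname{div}(\chi\zeta)=-\int\chi\,\zeta\cdot\nabla u$. We conclude that
$$\limsup_k\int\chi|j_k|^p\le\int_O\chi\big(|\zeta|^p+(j-\zeta)\cdot\nabla u\big). \tag{26}$$
By density, (26) holds for all $\zeta\in L^p(O)$.

By weak lower semicontinuity, (26) shows that $j$ minimizes $\zeta\mapsto\int_O\chi(|\zeta|^p-\zeta\cdot\nabla u)$. Hence $\nabla u=p|j|^{p-2}j$. By (25), $u$ is a weak solution of the $p'$-Laplace equation in $O$, with zero Neumann data on $\partial O\cap B_{1/2}$.

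For such solutions on convex domains, Banerjee and Lewis [18, Theorem 1.1] prove
$$\sup_{O\cap B_{1/8}}|\nabla u|^{p'}\le C\int_O|\nabla u|^{p'},$$
where $C$ depends only on $d$, $p$ and a lower bound for the volume of $O\cap B_{1/8}$. Thus $|j|\lesssim1$ on $O\cap B_{1/8}$.

Take $\zeta=j$ in (26), with $\mathbf 1_{B_{2\theta}}\le\chi\le\mathbf 1_{B_{3\theta}}$. Then
$$\limsup_k\frac{E(0,\theta)}{E(0,1)}\lesssim\theta^{-d}\int_O\chi|j|^p\lesssim1.$$
The constant does not depend on $\theta$, which proves (23).

**Step 3: iteration.** Choose $\theta$ with $C_0^{1/p}\le\theta^{-\varepsilon}$, and take the corresponding $\delta$. Put $r_k=\delta\theta^k$ and $e_k=E(z,r_k)^{1/p}$. By duality $\pi$ is optimal, so its total cost is at most $(2h)^p$. Thus $e_0\le2\delta^{-d/p}h$.

Let $C_1=\max(2\delta^{-d/p},\theta^{-d/p}/\delta)$. We show by induction that $e_k\le C_1h\theta^{-\varepsilon k}$ as long as $r_k\ge h^{1-\varepsilon}$.

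If $e_k\le h/\delta$, then $e_{k+1}\le\theta^{-d/p}e_k\le C_1h$. Otherwise (23) applies and gives $e_{k+1}\le\theta^{-\varepsilon}e_k$. Indeed, for small $h$,
$$e_k\le C_1hr_k^{-\varepsilon}\le\delta r_k,$$
because $r_k^{1+\varepsilon}\ge h^{1-\varepsilon^2}$.

At the last such $k$, we have $r_k\asymp h^{1-\varepsilon}$ and $e_k\lesssim h^{1-\varepsilon}$. Applying (22) with $z=x$ gives $|x-y|\lesssim h^{1-\varepsilon}$ for every contact pair. ∎
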